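# Lipschitz Thresholds for Maps of Spheres and Projective Spaces under Suspension

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $f:S^m\to S^n$ be a map between unit spheres and let $L>\sqrt6$. If the Lipschitz constant of $f$ exceeds $L$, we deform a suspension of $f$ so that this constant drops by a factor depending only on $L$. It follows that, after stabilization, the $L$-Lipschitz maps have the weak homotopy type of the space of all maps. For odd maps, which are the lifts of maps between real projective spaces, we determine the threshold exactly: the same statement holds for every $L>3$ and fails for every $L<3$. As applications, the least Lipschitz constant of any stable homotopy class other than $0$ and $\pm1$ tends to a number between $2$ and $\sqrt6$, and the least Lipschitz constant of a self-map of $\mathbb{RP}^n$ of any odd degree $d\neq\pm1$ tends to $3$.

# 1 Introduction

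A pointwise bound on the differential of a map can determine its homotopy class. Using the mean curvature flow of the graph, Wang [17] showed that an area decreasing map $S^m\to S^2$ is homotopic to a constant, and Tsui and Wang [15] extended this to every target $S^n$, $n\geq2$. Tsai, Tsui and Wang [14] showed, for $m\geq n\geq 2$, that it suffices to stretch areas by less than $(2m-n-1)/(n-1)$. The converse problem is to find how much stretching a given class really requires. For the Lipschitz constant it goes back to Olivier [12], Lawson [10], Roitberg [13] and Gromov [5]. The Hopf fibrations are known to be minimizers [4]. For torsion classes, Guth [8] observes that there is no good candidate for a minimizer, and Cheng [3] notes that almost none of them has a representative with a known Lipschitz constant. In this article we study the converse problem under suspension, for single maps and for families.

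All spheres have radius one and dimension at least one, and $\operatorname{Lip}f$ is the Lipschitz constant for geodesic distance. The $N$-fold suspension of $f:S^m\to S^n$ is
$$\Sigma^Nf(x,u)=\big(|x|\,f(x/|x|),\,u\big),\qquad (x,u)\in S^{m+N}\subset\mathbb R^{m+1}\times\mathbb R^N .$$
Let $\mathfrak M$ be the mapping telescope of the spaces of continuous maps $S^{m+N}\to S^{n+N}$ under suspension, each with the uniform topology. Its homotopy groups are the stable homotopy groups of spheres. For $L\geq1$ the maps with $\operatorname{Lip}f\leq L$ form a sub-telescope $\mathfrak L_L\subset\mathfrak M$.

**Theorem A** *Let $L>\sqrt6$. For all $m$ and $n$, the inclusion $\mathfrak L_L\subset\mathfrak M$ is a weak homotopy equivalence. Moreover, there is $C=C(L)$ such that, if $\Lambda\geq1$ and $f:S^m\to S^n$ is $\Lambda$-Lipschitz, then $\Sigma^Nf$ is homotopic to an $L$-Lipschitz map for some $N\leq C(m+1)\Lambda^C$.*

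Thus any compact family of maps can be made $L$-Lipschitz after suspension, and so can any homotopy between $L$-Lipschitz families. On the other hand, a map with $\operatorname{Lip}f<2$ is homotopic to a constant or to an isometry (Proposition 2.3). The transition therefore occurs between $2$ and $\sqrt6\approx2.449$. We do not know where in this interval it lies.

For projective spaces we locate it exactly. A map is *odd* if $f(-x)=-f(x)$. For $m,n\geq 2$, odd maps are the lifts of the maps $\mathbb{RP}^m\to\mathbb{RP}^n$ that are nontrivial on fundamental groups, and lifting preserves the Lipschitz constant. Let $\mathfrak L_L^{\rm odd}\subset\mathfrak M^{\rm odd}$ be the telescopes of odd maps. For $m=n$, the higher homotopy groups of $\mathfrak M^{\rm odd}$ are the stable homotopy groups of $\mathbb{RP}^\infty_+$ [1], so they contain those of spheres.

**Theorem B** *Let $L>3$. For all $m\leq n$, the inclusion $\mathfrak L^{\rm odd}_L\subset\mathfrak M^{\rm odd}$ is a weak homotopy equivalence, and the bound on $N$ in Theorem A holds for odd maps and odd homotopies. The number $3$ is optimal: if $m=n$ and $1\leq L<3$, the inclusion is not surjective on path components.*

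Both theorems come from one inequality. We bend the equator $S^m\subset S^{m+N}$ into the graph of $\varepsilon\chi$, where $\chi:S^m\to\mathbb R^N$. This lengthens the equator, which lowers the Lipschitz constant. It also curves the equator, which raises the Lipschitz constant nearby. The model for the computation is the condition that the first effect dominates at Lipschitz constant $L$:
$$|\chi''+\chi|^2<(L^2-1)\big(|\chi'|^2-|\chi|^2\big)$$
along every unit speed great circle. For the tensor power $\chi(x)=x^{\otimes j}$, $j\geq2$, this reads $L^2>3j$. The gain is independent of the dimension, so the step can be repeated. The square gives Theorem A, and the cube, which is odd, gives Theorem B.

Lengthening a submanifold by small oscillations in new directions is Nash's idea [11]. The competition between expansion and curvature in high dimensions is studied for immersions by Gromov [7]. The bound on $N$ uses a random projection, as in Candès and Plan [2].

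The following are applications to individual homotopy classes.

**Corollary 1** *Let $\alpha\in\pi_k^s$ be different from $0$, and from $\pm1$ if $k=0$. For every $\varepsilon>0$ and all large $n$, the least Lipschitz constant of a map $S^{n+k}\to S^n$ representing $\alpha$ lies in $[2,\sqrt6+\varepsilon]$. In particular, $\alpha$ has a smooth representative that stretches areas by at most $6+\varepsilon$.*

**Corollary 2** *For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If $d$ is odd, $|d|\geq3$ and $n\geq C_\varepsilon\log|d|$, then the least Lipschitz constant of an odd map $S^n\to S^n$ of degree $d$ lies in $[3,3+\varepsilon]$.*

By Corollary 1, the area decreasing condition of [15, 17] is within a factor $6$ of optimal for every nonzero stable class. For comparison, the Hopf map $S^3\to S^2$ has Lipschitz constant $2$ and stretches areas by $4$. In Corollary 2 the order $\log|d|$ cannot be lowered, since $|\deg f|\leq(\operatorname{Lip}f)^n$. In Corollary 1 we do not bound $n$ in terms of $k$ alone, because the construction starts from an arbitrary representative.

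# 2 Analysis of Lipschitz maps between spheres

Put $E=\mathbb R^{m+1}$. The *cone* over $f:S^m\to S^n$ is the map $P_f:E\to\mathbb R^{n+1}$ given by $P_f(x)=|x|f(x/|x|)$ and $P_f(0)=0$. It satisfies $|P_f(x)|=|x|$.

We estimate Lipschitz constants by speeds along geodesics. Suppose $F$ is a Lipschitz map from a sphere to a Euclidean space and never vanishes. Along any geodesic, almost everywhere,
$$\big|(F/|F|)'\big|\leq|F'|/|F|.\tag{2.1}$$

**Proposition 2.1** *The cone $P_f$ is Lipschitz with constant $\max(1,\operatorname{Lip}f)$. For $c\geq1$, the map*
$$(x,u)\mapsto\frac{(P_f(x),\,cu)}{|(P_f(x),\,cu)|}$$
*on $S^{m+N}$ has Lipschitz constant at most $\max(c,\operatorname{Lip}f)$.*

*Proof.* Along a curve $x=r\sigma$ with $r>0$ and $|\sigma|=1$, we have $|(P_f\circ x)'|^2=r'^2+r^2|(f\circ\sigma)'|^2$. This gives the first statement for segments that miss the origin, and continuity gives it for all segments. The second follows from (2.1), since the denominator is at least $1$. □

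The case $c=1$ shows that suspension preserves the bound $\operatorname{Lip}f\leq L$ when $L\geq1$.

**Proposition 2.2** *Let $f_z:S^m\to S^n$ be a continuous family over a compact space $Z$, and let $0<\rho<1$. There is a homotopy $f_{z,t}$, $0\le t\le1$, starting at $f_z$, with $\operatorname{Lip}f_{z,t}\leq\rho^{-1}\operatorname{Lip}f_z$. The maps $f_{z,1}$ are smooth and have Lipschitz constants bounded uniformly in $z$. If $f_z$ is odd, so is $f_{z,t}$.*

*Proof.* Let $\varphi$ be a smooth probability density on $SO(m+1)$ and put
$$\bar f_z(x)=\int f_z(gx)\varphi(g)\,dg .$$
These maps are smooth, with derivatives bounded in terms of $\varphi$. If $\varphi$ is supported close enough to the identity, then $|\bar f_z-f_z|\leq1-\rho$ for all $z$. Hence $(1-t)f_z+t\bar f_z$ has norm at least $\rho$. Its speed along unit speed geodesics is at most $\operatorname{Lip}f_z$. Normalize it and apply (2.1). □

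The next proposition is classical; see [10], [12] and [6, Chapter 2]. We include the short proof.

**Proposition 2.3** *If $f:S^m\to S^n$ is not homotopic to a constant and $\operatorname{Lip}f<2$, then $m=n$ and $\deg f=\pm1$.*

*Proof.* The map $f$ is onto. Choose $\delta>0$ with $\pi-\delta>\frac\pi2\operatorname{Lip}f$. Cover $S^n$ by finitely many balls $B(y_i,\delta)$, with a subordinate partition of unity $\phi_i$, and choose $x_i\in f^{-1}(-y_i)$. If $f(x)\in B(y_i,\delta)$, then $d(x,x_i)>\pi/2$. Therefore $g=-\sum\phi_ix_i$ satisfies $\langle g(f(x)),x\rangle>0$ for all $x$. So $g$ never vanishes and $(g/|g|)\circ f$ is homotopic to the identity. The conclusion follows on $m$-th homology. □

For odd maps the corresponding number is $3$. The proof uses Morse theory on a loop space, in the manner of [5].

**Proposition 2.4** *An odd map $f:S^n\to S^n$ with $\operatorname{Lip}f<3$ has degree $\pm1$.*

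*Proof.* If $n=1$, the degree is odd and at most $\operatorname{Lip}f$ in absolute value. Let $n\geq2$. By Proposition 2.2 we may assume that $f$ is smooth.

Let $\mathcal O$ be the set of $H^1$ loops $\gamma:\mathbb R/2\pi\mathbb Z\to S^n$ with $\gamma(t+\pi)=-\gamma(t)$, and let
$$\mathcal E(\gamma)=\frac1{2\pi}\int|\gamma'|^2\,dt .$$
On the free loop space, $\mathcal E$ satisfies the Palais–Smale condition, its negative gradient flow exists for all positive time, and its critical points are the closed geodesics and the constant loops [9, Chapter 1]. The flow commutes with shifts of $t$ and with $\gamma\mapsto-\gamma$, so it preserves the closed set $\mathcal O$. The critical points in $\mathcal O$ are great circles with odd integer speed. Hence there is no critical value on $\mathcal O$ between $1$ and $9$. For every $\delta>0$, the flow carries $\mathcal O\cap\{\mathcal E\leq9-\delta\}$ into $\{\mathcal E\leq1+\delta\}$ in a finite time $T$.

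Let $V\subset\mathcal O$ be the manifold of unit speed great circles $a\cos t+b\sin t$. A loop in $\mathcal O$ has only odd harmonics. If its energy is at most $1+\delta$, the sum of its harmonics of order at least $3$ is $O(\sqrt\delta)$ in $H^1$, hence also uniformly. Its first harmonic is then within $O(\sqrt\delta)$ of $V$. For small $\delta$, let $r(\gamma)$ be the point of $V$ nearest to that first harmonic. The map $r$ commutes with shifts, and $r(\gamma)$ is uniformly close to $\gamma$.

For $\gamma\in V$, the loop $f\circ\gamma$ lies in $\mathcal O$ and has energy at most $(\operatorname{Lip}f)^2<9$. Flowing for time $T$ and applying $r$ defines an $S^1$-equivariant map $\Phi:V\to V$. If $p(\gamma)=\gamma(0)$, then $p\circ\Phi$ is homotopic to $f\circ p$.

The quotient $V/S^1$ is the complex quadric in $\mathbb{CP}^n$. The Euler class $e$ of $V\to V/S^1$ is the hyperplane class up to sign, so $e^{n-1}$ is a nonzero class of top degree. Since $\Phi$ is a map of principal bundles, it preserves $e$. Thus the induced map of the quadric has degree $1$, and so does $\Phi$.

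On the other hand, $p:V\to S^n$ is an oriented $S^{n-1}$-bundle. By homotopy lifting, $\Phi$ is homotopic to a fiber preserving map over $f$. Its degree is therefore $\deg f$ times the degree on a fiber. Hence $\deg f=\pm1$. □

# 3 Stretching inequality for tensor powers

In this section $j\in\{2,3\}$ and $0<\theta\leq\frac12$. A linear map $Q$ from $E^{\otimes j}$ to a Euclidean space $U$ is *$\theta$-admissible* if
$$(1-\theta)|S|^2\leq|QS|^2\leq(1+\theta)|S|^2$$
whenever $S\in\Pi^{\otimes j}$ for a subspace $\Pi\subset E$ of dimension at most $3$. The identity of $E^{\otimes j}$ is admissible, and it suffices for everything except the bounds on $N$. For those we use the following lemma, whose matrix case is [2, Theorem 2.3].

**Lemma 3.1** *There is a $\theta$-admissible map with $\dim U\leq C(\theta)\dim E$.*

*Proof.* Let $0<\delta\leq\frac1{10}$, and let $\mathcal N$ be a $\delta$-net in the unit sphere of $E$ with at most $(3/\delta)^{\dim E}$ points. Let $Q$ be a random matrix with $N$ rows and independent Gaussian entries of variance $1/N$. On a fixed subspace of dimension at most $27$, $Q$ multiplies all norms by factors in $[1-\delta,1+\delta]$, except with probability at most $Ce^{-c\delta^2N}$ [16, Theorem 4.6.1]. By the union bound, for some $N\leq C(\delta)\dim E$ there is a $Q$ with this property on $\operatorname{span}(a_1,a_2,a_3)^{\otimes j}$ for all $a_1,a_2,a_3\in\mathcal N$.

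Let $M$ be the maximum of $|Q(b_1\otimes\dots\otimes b_j)|$ over unit vectors $b_i$. Replacing the $b_i$ one at a time by net points gives $M\leq1+\delta+j\delta M$, so $M\leq2$.

Now expand a unit tensor $S\in\Pi^{\otimes j}$ in an orthonormal basis of $\Pi$, and replace the basis vectors by net points. The resulting tensor $S'$ satisfies $|S-S'|\leq81\delta$ and $|Q(S-S')|\leq162\delta$. Hence $|QS|=1+O(\delta)$, and it remains to take $\delta$ small. □

Fix a $\theta$-admissible $Q$ and put $\chi(x)=Q(x^{\otimes j})$. For $0\leq\varepsilon\leq1$, define two functions on the unit sphere of $E\times U$:
$$y=x+\varepsilon\,(d\chi_x)^*u\in E,\qquad w=u-\varepsilon\chi(x)\in U.\tag{3.1}$$
Fix also a number $K$ with $3j<K\leq10$. At a point $(x,u)$ of the sphere, and for a unit tangent vector $(\xi,\eta)$ there, we compare
$$A=|dy|^2+(1-\theta)|dw|^2\qquad\text{and}\qquad B=|y|^2+K|w|^2 .$$
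Here $dy$ and $dw$ are the derivatives in the direction $(\xi,\eta)$. All implied constants below are absolute. In particular they do not depend on $\dim E$ or $\dim U$.

We first record the sizes of the derivatives of $\chi$. For $|x|\leq1$, admissibility gives
$$|\chi(x)|\leq2,\qquad|d\chi_x(\zeta)|\leq2j|\zeta|,\qquad|d^2\chi_x(\zeta,\zeta')|\leq2j^2|\zeta||\zeta'|.\tag{3.2}$$
Put $s^2=|u|^2+|\eta|^2$. Then
$$|x|^2=1-|u|^2,\qquad|\xi|^2=1-|\eta|^2,\qquad|\langle x,\xi\rangle|=|\langle u,\eta\rangle|\leq s^2 .$$

Let $T_0=x^{\otimes j}$, and let $T_1,T_2$ be the first and second derivatives of $(x+t\xi)^{\otimes j}$ at $t=0$. If $x$ and $\xi$ are orthonormal, these tensors are mutually orthogonal, with squared norms $1$, $j$ and $2j(j-1)$. In general their inner products are fixed polynomials in $|x|^2$, $|\xi|^2$ and $\langle x,\xi\rangle$, so they differ from these values by $O(s^2)$. All three tensors lie in $\operatorname{span}(x,\xi)^{\otimes j}$. Setting
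$$W=(K-j)\chi(x)+d^2\chi_x(\xi,\xi)=Q\big((K-j)T_0+T_2\big),$$
we obtain
$$\begin{aligned}|\chi(x)|^2&=1+O(s^2+\theta),\\ |d\chi_x(\xi)|^2&=j+O(s^2+\theta),\\ |W|^2&=(K-j)^2+2j(j-1)+O(s^2+\theta).\end{aligned}\tag{3.3}$$

Next we differentiate (3.1):
$$dy=\xi+\varepsilon\big((d\chi_x)^*\eta+v\big),\qquad dw=\eta-\varepsilon\,d\chi_x(\xi),$$
where $v\in E$ is defined by $\langle v,\zeta\rangle=\langle u,d^2\chi_x(\xi,\zeta)\rangle$. By (3.2), $|(d\chi_x)^*\eta+v|=O(s)$. Therefore
$$\begin{aligned}|dy|^2&=|\xi|^2+2\varepsilon\langle\eta,d\chi_x(\xi)\rangle+2\varepsilon\langle u,d^2\chi_x(\xi,\xi)\rangle+O(\varepsilon^2s^2),\\ |dw|^2&=|\eta|^2-2\varepsilon\langle\eta,d\chi_x(\xi)\rangle+\varepsilon^2|d\chi_x(\xi)|^2 .\end{aligned}$$
In $A$ the terms containing $\langle\eta,d\chi_x(\xi)\rangle$ cancel up to a factor $\theta$. This is the purpose of the correction term in $y$. What remains of them satisfies
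$$2\varepsilon\theta\,|\langle\eta,d\chi_x(\xi)\rangle|\leq\tfrac\theta2|\eta|^2+O(\theta\varepsilon^2).$$
Using (3.3), we get
$$A\leq1-\tfrac\theta2|\eta|^2+2\varepsilon\langle u,d^2\chi_x(\xi,\xi)\rangle+j\varepsilon^2+O\big(\varepsilon^2(s^2+\theta)\big).\tag{3.4}$$

For $B$ we use Euler's identity $d\chi_x(x)=j\chi(x)$. It gives $|y|^2\geq|x|^2+2j\varepsilon\langle u,\chi(x)\rangle$. Expanding $|w|^2$ and using (3.3),
$$B\geq1+(K-1)|u|^2-2\varepsilon(K-j)\langle u,\chi(x)\rangle+K\varepsilon^2-O\big(\varepsilon^2(s^2+\theta)\big).\tag{3.5}$$
Subtract (3.4) from (3.5):
$$B-A\geq(K-1)|u|^2+\tfrac\theta2|\eta|^2-2\varepsilon\langle u,W\rangle+(K-j)\varepsilon^2-O\big(\varepsilon^2(s^2+\theta)\big).$$
Now apply
$$2\varepsilon|\langle u,W\rangle|\leq(K-1-\theta)|u|^2+\frac{\varepsilon^2|W|^2}{K-1-\theta}$$
together with the last line of (3.3). The coefficient of $\varepsilon^2$ that results is
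$$\beta=K-j-\frac{(K-j)^2+2j(j-1)}{K-1}=\frac{(j-1)(K-3j)}{K-1}>0 .$$
Thus, for an absolute constant $C_1\geq1$,
$$B-A\geq\tfrac\theta2s^2+\beta\varepsilon^2-C_1\varepsilon^2(s^2+\theta).\tag{3.6}$$

If $\theta\leq\beta/(2C_1)$ and $\varepsilon^2\leq\theta/(2C_1)$, then (3.6) gives $B-A\geq\beta\varepsilon^2/2$. In particular $B>0$ when $\varepsilon>0$, and clearly $B\geq1$ when $\varepsilon=0$. Finally, $A$ is bounded by an absolute constant, by (3.2). We have proved the following.

**Proposition 3.1** *Let $j\in\{2,3\}$ and $3j<K\leq10$. For every sufficiently small $\theta>0$, depending only on $K$ and $j$, there are $\varepsilon_0,\gamma>0$, depending only on $K$, $j$ and $\theta$, with the following property. For every $E$, every $\theta$-admissible $Q$ and every $0\leq\varepsilon\leq\varepsilon_0$, the functions (3.1) never vanish simultaneously, and*
$$(1+\gamma\varepsilon^2)\big(|dy|^2+(1-\theta)|dw|^2\big)\leq|y|^2+K|w|^2\tag{3.7}$$
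*for every unit tangent vector of the unit sphere of $E\times U$.*

# 4 Proof of Theorems

We first convert (3.7) into a deformation of maps.

**Proposition 4.1** *Let $j\in\{2,3\}$ and $L>\sqrt{3j}$. There are $\rho<1$ and $C_2$, depending only on $L$ and $j$, with the following property. For all $m$ and $n$ there are $N\leq C_2(m+1)$ and maps $H_tf:S^{m+N}\to S^{n+N}$, depending continuously on $t\in[0,1]$ and on the continuous map $f:S^m\to S^n$, such that $H_0f=\Sigma^Nf$ and*
$$\operatorname{Lip}H_tf\leq\max(L,\operatorname{Lip}f),\qquad\operatorname{Lip}H_1f\leq\rho\max(L,\operatorname{Lip}f).\tag{4.1}$$
*If $j=3$ and $f$ is odd, then every $H_tf$ is odd.*

*Proof.* Choose $K\in(3j,10]$ with $K<L^2$. Choose $\theta$ so small that Proposition 3.1 applies and $K\leq(1-\theta)L^2$. Take $Q$ from Lemma 3.1 and identify $U$ with $\mathbb R^N$. For $0\leq\varepsilon\leq\varepsilon_0$ put
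$$F_\varepsilon=\big(P_f(y),\sqrt K\,w\big):S^{m+N}\to\mathbb R^{n+1}\times\mathbb R^N .$$
Then $|F_\varepsilon|^2=|y|^2+K|w|^2$, which is positive and independent of $f$. So $F_\varepsilon/|F_\varepsilon|$ is defined and depends continuously on $f$ and $\varepsilon$.

Suppose $\Lambda=\max(L,\operatorname{Lip}f)$ is finite. Along a unit speed geodesic, Proposition 2.1 and (3.7) give, almost everywhere,
$$|F_\varepsilon'|^2\leq\Lambda^2|y'|^2+K|w'|^2\leq\Lambda^2\big(|y'|^2+(1-\theta)|w'|^2\big)\leq\frac{\Lambda^2}{1+\gamma\varepsilon^2}\,|F_\varepsilon|^2 .$$
By (2.1),
$$\operatorname{Lip}(F_\varepsilon/|F_\varepsilon|)\leq(1+\gamma\varepsilon^2)^{-1/2}\Lambda .$$

The homotopy $H_t$ has two parts. First let $c$ increase from $1$ to $\sqrt K\leq L$ in Proposition 2.1. This joins $\Sigma^Nf$ to $F_0/|F_0|$. Then let $\varepsilon$ increase from $0$ to $\varepsilon_0$. The bounds (4.1) hold with $\rho=(1+\gamma\varepsilon_0^2)^{-1/2}$.

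If $j=3$, then $\chi$ is odd and $d\chi$ is even. Hence $y$ and $w$ are odd functions of $(x,u)$, and the construction preserves oddness. □

We now prove Theorem A, which we restate.

**Theorem A** *Let $L>\sqrt6$. For all $m$ and $n$, the inclusion $\mathfrak L_L\subset\mathfrak M$ is a weak homotopy equivalence. Moreover, there is $C=C(L)$ such that, if $\Lambda\geq1$ and $f:S^m\to S^n$ is $\Lambda$-Lipschitz, then $\Sigma^Nf$ is homotopic to an $L$-Lipschitz map for some $N\leq C(m+1)\Lambda^C$.*

*Proof.* Use Proposition 4.1 with $j=2$, and write $T$ for the operation $H_1$ in whatever dimension it is applied. The factor $\rho$ is the same in all dimensions. By induction on $r$,
$$\operatorname{Lip}T^rf\leq\max(L,\rho^r\Lambda)\qquad\text{if }\operatorname{Lip}f\leq\Lambda.\tag{4.2}$$
Also $T^rf$ is homotopic to a suspension $\Sigma^Nf$ with
$$m+1+N\leq(1+C_2)^r(m+1).$$
Taking $r=\lceil\log\Lambda/\log(1/\rho)\rceil$ proves the second statement.

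For the first, let $(Z,Z_0)=(D^i,S^{i-1})$ with $i\geq0$. Let $f_z$, $z\in Z$, be a continuous family of maps between spheres of fixed dimensions, with $\operatorname{Lip}f_z\leq L$ for $z\in Z_0$. Call a homotopy of such a family *allowed* if this bound holds over $Z_0$ at all times. A compact subset of a telescope lies in a finite stage. It is therefore enough to find an allowed homotopy from some suspension of the family to a family that is $L$-Lipschitz over all of $Z$.

By (4.1), $H_t$ is an allowed homotopy from $\Sigma^Nf_z$ to $Tf_z$, and $\operatorname{Lip}Tf_z\leq\rho L$ over $Z_0$. Apply Proposition 2.2 to $Tf_z$ with this value of $\rho$. The resulting homotopy is allowed, and it ends at a family $g_z$ whose Lipschitz constants are bounded by some $\Lambda$ over all of $Z$. By (4.2), $T^rg_z$ is $L$-Lipschitz over $Z$ for large $r$.

Each application of $T$ is joined to a suspension by an allowed homotopy. Suspensions of allowed homotopies are allowed, by Proposition 2.1. Suspending these finitely many homotopies to a common dimension and concatenating them completes the proof. □

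**Theorem B** *Let $L>3$. For all $m\leq n$, the inclusion $\mathfrak L^{\rm odd}_L\subset\mathfrak M^{\rm odd}$ is a weak homotopy equivalence, and the bound on $N$ in Theorem A holds for odd maps and odd homotopies. The number $3$ is optimal: if $m=n$ and $1\leq L<3$, the inclusion is not surjective on path components.*

*Proof.* For $L>3$, repeat the proof of Theorem A with $j=3$. Suspension, the homotopy $H_t$ and the smoothing of Proposition 2.2 all preserve oddness.

For optimality, the map $z\mapsto z^3$ of the circle is odd, so its suspensions define a component of $\mathfrak M^{\rm odd}$ of degree $3$. By Proposition 2.4, this component does not meet $\mathfrak L_L^{\rm odd}$ when $L<3$. □

*Proof of Corollary 1.* The lower bound is Proposition 2.3. For any $L>\sqrt6$, Theorem A gives an $L$-Lipschitz representative of $\alpha$ in some dimension. Its suspensions are $L$-Lipschitz representatives in all higher dimensions. Proposition 2.2 makes them smooth at an arbitrarily small cost in the Lipschitz constant. A smooth $L$-Lipschitz map stretches areas by at most $L^2$. □

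*Proof of Corollary 2.* The lower bound is Proposition 2.4. For the upper bound write $d=1+2e$. We first construct an odd $16$-Lipschitz map of degree $d$ in a dimension $n_0=O(\log|d|)$.

Take a maximal set of points $p_i\in S^{n_0}$ such that the open balls $B(\pm p_i,\pi/8)$ are pairwise disjoint. The balls $B(\pm p_i,\pi/4)$ cover the sphere, and each occupies at most the fraction $\sin^{n_0}(\pi/4)=2^{-n_0/2}$ of its volume. So there are at least $|e|$ such points for a suitable $n_0\geq2$ with $n_0=O(\log|d|)$.

Around each of $|e|$ of these points, modify the identity map as follows, in polar coordinates $(r,v)$ centered at $p_i$:
$$(r,v)\mapsto\begin{cases}(\pi-16r,\ Rv),&0\leq r\leq\pi/16,\\ (2r-\pi/8,\ v),&\pi/16\leq r\leq\pi/8.\end{cases}$$
The modified map is $16$-Lipschitz. Its degree differs from that of the identity by $\pm1$, and we choose $R\in O(n_0)$ so that this sign is the sign of $e$. Modify the map around $-p_i$ so that it is odd. This changes the degree by the same amount again. The final map is odd, $16$-Lipschitz and of degree $d$.

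Apply Theorem B with $L=3+\varepsilon$ and $\Lambda=16$. It gives an odd $(3+\varepsilon)$-Lipschitz map of degree $d$ in a dimension at most $C_\varepsilon\log|d|$. Its suspensions cover all higher dimensions. □
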